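\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{Global existence for nonlinear thermoelasticity in generic three dimensional bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quasilinear system of thermoelasticity in a bounded domain of $\R^3$ whose boundary is clamped and held at constant temperature. Heat conduction is the only source of dissipation, and it does not act directly on shear waves. For a generic smooth domain we prove that small, regular initial data give global solutions, with no symmetry or null condition. The main step is a local energy estimate with loss of derivatives for the linear system. It also yields polynomial decay in three dimensional linear thermoelasticity.
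\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of small solutions to the equations of nonlinear thermoelasticity
\begin{equation}\label{main}
\begin{split}
u_{tt}&=\dv \psi_F(\nabla u,\theta),\\
(\theta_*+\theta)\,\partial_t N(\nabla u,\theta)&=\dv\big(k(\nabla u,\theta)\nabla\theta\big),
\qquad u|_{\partial\Omega}=0,\quad \theta|_{\partial\Omega}=0,
\end{split}
\end{equation}
in a smooth bounded domain $\Omega\subset\R^3$. Here $u$ is the displacement, $\theta_*+\theta$ is the temperature, $\theta_*>0$ is a constant, $\psi(F,\theta)$ is the free energy, $N=-\psi_\theta$ is the entropy and $k$ is the conductivity.

The motivation is a classical question: does heat conduction keep small elastic waves in a bounded body from forming shocks? In one dimension it does, by work of Slemrod \cite{Sl} and Racke--Shibata \cite{RS}. The difficulty in higher dimensions is already visible in the linear system
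\begin{equation}\label{lin}
\begin{split}
u_{tt}-\mu\Delta u-(\lambda+\mu)\nabla\dv u+\gamma\nabla\theta&=f,\\
c\,\theta_t-\kappa\Delta\theta+\gamma\dv u_t&=g,
\qquad u|_{\partial\Omega}=0,\quad \theta|_{\partial\Omega}=0.
\end{split}
\end{equation}
The temperature only sees $\dv u$. A shear wave loses energy only when a reflection converts part of it into a pressure wave, and along certain rays no conversion takes place. Our main result is that for most bodies this weak mechanism is sufficient.

\begin{theorem}\label{vague}
Assume that the material is isotropic at the linear level and that $\gamma\neq0$. Then for a generic smooth bounded domain $\Omega\subset\R^3$, all sufficiently small and regular compatible initial data give a global classical solution of \eqref{main}, which decays at a polynomial rate.
\end{theorem}

Generic is meant in the sense of Baire, in the $C^\infty$ topology. The domains are described by explicit conditions in Section 3, where the precise statement is Theorem~\ref{mainthm}. Some condition is needed for decay, because in a solid of revolution \eqref{lin} has undamped torsional modes. We make no claim about global existence in such exceptional domains.

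The proof adapts the scheme of Lindblad and Tohaneanu \cite{LT} for quasilinear waves close to Schwarzschild. There the local energy estimate degenerates at the photon sphere, so it cannot absorb the top order errors. The highest derivatives are instead estimated by commuting with $\partial_t$, whose commutators have decaying coefficients, and by elliptic estimates. The decay of these coefficients is recovered at a lower order, where a loss of derivatives is harmless. Related two-level arguments appear in \cite{MS,GT}, and \cite{DHRT} is a later development for black holes. In our problem the role of the photon sphere is played by the rays which stay in a plane, since they carry shear waves polarized normally to that plane.

The new technical ingredient is a local energy estimate for \eqref{lin}, Theorem~\ref{LE}. Planar rays cannot be removed by perturbation: in a strictly convex body the diameter and the inscribed triangle of largest perimeter are always such rays. They may also be stable, so one cannot count on waves leaving them. We show instead that a wave which stays divergence free along a nondegenerate planar periodic ray must be localized in both position and momentum more sharply than the uncertainty principle allows.

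The linear system has a long history. Dafermos \cite{Da} showed that the energy tends to zero when the Dirichlet Laplacian has no divergence free eigenfunction. Lebeau and Zuazua \cite{LZ} and Koch \cite{Ko} showed that the decay is in general not uniform; in particular it is not uniform in convex domains. Burq and Lebeau \cite{BL} characterized uniform decay in three dimensions in terms of polarized rays. Polynomial decay was proved in two dimensions in \cite{LZ}, and for the different system of magnetoelasticity in \cite{Du}. We know of no earlier polynomial rate for \eqref{lin} in a three dimensional domain where uniform decay fails. Corollary~\ref{lincor} gives one.

For the nonlinear system, local existence is due to Jiang and Racke \cite{JR1}. Global existence for small data is known in $\R^3$ under restrictions on the quadratic terms \cite{Ra}, and in bounded domains for radial solutions \cite{JMR}, which contain no shear waves. See \cite{JR2} for an account of this theory, and \cite{CMT} for weak solutions of a model with linear elastic part. To our knowledge, global existence of small solutions of \eqref{main} in a bounded three dimensional body without symmetry was open.

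Section 2 collects the facts we need about rays and defect measures. Section 3 contains the precise statement and the bootstrap argument. In Section 4 we prove the local energy estimate. Section 5 treats the highest derivatives, and Section 6 derives pointwise decay. In Section 7 we show that our conditions on $\Omega$ are generic.

\section{Rays and defect measures}

Throughout, $\Omega$ is bounded and connected, $\Gamma=\partial\Omega$ is smooth, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the solution, of $\epsilon$ and of the time interval.

Assume that no line has contact of infinite order with $\Gamma$. By a \emph{ray} we mean a generalized bicharacteristic in the sense of Melrose--Sj\"ostrand, defined for all $t\in\R$; see \cite{MSj} and \cite[Section 24.3]{Ho}. On a bounded time interval a ray consists of finitely many straight segments and gliding arcs, the latter being geodesics of $\Gamma$. It is reflected when it meets $\Gamma$ transversally, and otherwise its direction is continuous. Rays define a flow
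\[
\Phi_t(\rho)=(x(t),\xi(t)),\qquad \rho=(x,\xi),
\]
in which the speed is $|\xi|$ and a direction at $\Gamma$ is identified with its reflection. We regard $x(t)$ and $\xi(t)$ as functions of $\rho$.

A ray is \emph{planar} if it is contained in a plane, and \emph{transversal} if it meets $\Gamma$ only transversally. Let $\rho_0$ be an interior point, with $|\xi|=1$, of a transversal ray of period $T$. We call $t$ \emph{regular} if $\Phi_t\rho_0$ is an interior point. For such $t$ the map $\Phi_t$ is smooth and symplectic near $\rho_0$. The differential $d\Phi_T(\rho_0)$ preserves
\[
V_0=\operatorname{span}\{(\xi,0),(0,\xi)\},
\]
and the symplectic map $\PP$ which it induces on $\R^6/V_0$ is the linearized Poincar\'e map.

A \emph{bouncing ball} is a transversal ray which runs back and forth on a segment normal to $\Gamma$ at both ends. We denote by $K_1,K_2$ the second fundamental forms at the two ends, taken with respect to the inner normals. Both are symmetric operators on the plane orthogonal to the segment.

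Let $P=-h^2\Delta$ with Dirichlet conditions, let $U(t)=e^{-itP/2h}$, and let $\Op$ be the semiclassical Weyl quantization on $\R^3$. Functions on $\Omega$ are extended by zero. We use two known results. The first is the propagation theorem for defect measures \cite{GL,Le,BL}; see \cite{GSW} for this semiclassical form.

\begin{theorem}\label{measure}
Let $h\to0$ along a sequence, and let $v_h\in H^2\cap H^1_0(\Omega)$ be bounded in $L^2$, with $\|(P-1)v_h\|=o(h)$. Then along a subsequence
\[
\la\Op(a)v_h,v_h\ra\to\int a\,d\m,\qquad a\in C_c^\infty(\R^6),
\]
where $\m$ is a measure on $\overline\Omega\times\mathbb S^2$ of total mass $\lim\|v_h\|^2$. It gives no mass to the set where $x\in\Gamma$ and $\xi$ is transversal to $\Gamma$, and it is invariant under $\Phi_t$.
\end{theorem}

The second is Egorov's theorem with transversal reflections; see \cite[Appendix]{DZ}. If $\rho_0$ is as above, $t$ is regular, and $a$ is supported close enough to $\Phi_t\rho_0$, then
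\begin{equation}\label{egorov}
U(-t)\Op(a)U(t)=\Op(a\circ\Phi_t)+O(h)_{L^2(\Omega)\to L^2(\Omega)}.
\end{equation}

\section{Main theorem}

We assume that $\psi$ and the symmetric matrix $k$ are smooth near $(0,0)$, and that
\begin{equation}\label{psi}
\begin{split}
\psi(F,\theta)&=\tfrac\mu4|F+F^T|^2+\tfrac\lambda2(\tr F)^2-\gamma\theta\tr F-\tfrac c2\theta^2+O(|F|^3+|\theta|^3),\\
k(0,0)&=\kappa\theta_*I,
\end{split}
\end{equation}
with $\mu,\lambda+\mu,c,\kappa>0$ and $\gamma\ne0$. Affine terms in $\psi$ would not change the equations. Nothing is required of the higher order terms. After division of its second equation by $\theta_*+\theta$, the system \eqref{main} takes the form \eqref{lin}, where $f$ and $g$ are at least quadratic.

We say that $\Omega$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] No nonzero $u\in H^1_0(\Omega;\C^3)$ satisfies $(\Delta+\tau^2)u=0$ and $\dv u=0$ for some $\tau\in\R$.
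\item[(A2)] No line has contact of infinite order with $\Gamma$.
\item[(A3)] Every planar ray is periodic and transversal, and $1$ is not an eigenvalue of its Poincar\'e map.
\item[(A4)] For every bouncing ball, $\PP$ has four distinct eigenvalues and $K_1K_2\neq K_2K_1$.
\end{itemize}
Condition (A1) is that of \cite{Da}, and it is necessary for the linear solutions to decay. By Proposition~\ref{generic} below, a generic domain is admissible. In particular, admissible domains are dense among the strictly convex ones.

Fix an integer $s\ge40$ and let $m=\lfloor s/2\rfloor+2$. We use the high and low norms
\begin{align*}
E(t)&=\sum_{j\le s}\|\partial_t^ju\|_{H^{s-j}}^2+\sum_{j\le s-2}\|\partial_t^j\theta\|_{H^{s-j}}^2+\|\partial_t^{s-1}\theta\|^2,\\
\Lambda(t)&=\sum_{|\alpha|\le m}\|\partial_{t,x}^\alpha(u,\theta)\|_{L^\infty(\Omega)}.
\end{align*}
By Sobolev embedding $\Lambda\lesssim E^{1/2}$. We also use the physical energy
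\[
\E(t)=\int_\Omega\tfrac12|u_t|^2+\psi+\theta N\,dx .
\]
Since $\partial_t(\psi+\theta N)=\psi_F:\nabla u_t+\theta\,\partial_tN$, we have for small $\Lambda$
\begin{equation}\label{energy}
\E\approx\|u_t\|^2+\|\nabla u\|^2+\|\theta\|^2,\qquad
\frac{d\E}{dt}=-\int_\Omega\frac{\theta_*\,k\nabla\theta\cdot\nabla\theta}{(\theta_*+\theta)^2}\,dx\approx-\|\nabla\theta\|^2 .
\end{equation}

The data $(u,u_t,\theta)|_{t=0}$ determine all time derivatives at $t=0$ through \eqref{main}. They are \emph{compatible} if $E(0)<\infty$, $\partial_t^ju(0)\in H_0^1$ for $j\le s-1$, and $\partial_t^j\theta(0)\in H^1_0$ for $j\le s-2$. Small data in $C_c^\infty(\Omega)$ are an example.

We quote the local theory from \cite{JR1}; see also \cite[Chapter 5]{JR2}. Compatible data with $E(0)$ below a fixed small constant give a unique solution on a time interval of fixed length. Each derivative appearing in $E$ is continuous in $t$ with values in the corresponding space, and $\partial_t^{s-1}\theta\in L^2_tH^1_0$. Solutions are always understood to be in this class.

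\begin{theorem}\label{mainthm}
Let $\Omega$ be admissible, assume \eqref{psi}, and let $s\geq40$. There is $\epsilon_0>0$ such that compatible data with $E(0)\le\epsilon^2\le\epsilon_0^2$ give a unique global solution of \eqref{main}. It satisfies
\begin{equation}\label{bounds}
E(t)\lesssim\epsilon^2,\qquad \E(t)\lesssim\epsilon^2\la t\ra^{-(s-5)/4},\qquad \Lambda(t)\lesssim\epsilon\la t\ra^{-3/2}.
\end{equation}
\end{theorem}

The same estimates give the following linear result. Let $\mathcal A$ be the generator of the contraction semigroup defined by \eqref{lin}, with $f=g=0$, on $\mathcal H=H_0^1\times L^2\times L^2$. We do not claim that the exponent is optimal.

\begin{corollary}\label{lincor}
If $\Omega$ is admissible and $\alpha<1/4$, then
\[
\|e^{t\mathcal A}V\|_{\mathcal H}^2\le C_\alpha\la t\ra^{-\alpha}\|V\|^2_{D(\mathcal A)},\qquad t\geq0.
\]
\end{corollary}

We now give the bootstrap argument for Theorem~\ref{mainthm}; the two estimates it uses are proved in the following sections. Assume that the solution exists on $[0,T_*]$ and that on this interval
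\begin{equation}\label{boot}
\Lambda(t)\le\epsilon^{1/2}\la t\ra^{-5/4}.
\end{equation}
This holds for a short time, because $\Lambda(0)\lesssim\epsilon$. The right side of \eqref{boot} is integrable, so Theorem~\ref{higher} gives $E\lesssim\epsilon^2$ on $[0,T_*]$. Theorem~\ref{decay} then gives the other two bounds in \eqref{bounds}, with constants independent of $T_*$. For small $\epsilon$ the last of them improves \eqref{boot} by a factor $1/2$. The bound on $E$ allows us to continue the solution past $T_*$ by a fixed amount of time. By continuity the solution is global and satisfies \eqref{bounds}.

\section{Local energy estimates for the linear system}

In this section we prove the following estimate.

\begin{theorem}\label{LE}
Let $\Omega$ be admissible. If $(u,\theta)\in H^4(\R\times\Omega)$ solves \eqref{lin}, then
\begin{equation}\label{LEest}
\|u\|_{H^1(\R\times\Omega)}\lesssim\|\theta\|_{H^4(\R\times\Omega)}+\|f\|_{H^2(\R\times\Omega)}+\|g\|_{H^2(\R\times\Omega)}.
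\end{equation}
\end{theorem}

It is a consequence of a quantitative form of (A1).

\begin{proposition}\label{res}
Let $\Omega$ be admissible. For all $\tau\in\R$ and $u\in H^1_0(\Omega;\C^3)$,
\begin{equation}\label{resest}
\|\nabla u\|\lesssim\la\tau\ra^2\big(\|(\Delta+\tau^2)u\|_{H^{-1}}+\|\dv u\|\big).
\end{equation}
\end{proposition}

We will argue by contradiction, and we begin with four lemmas on sequences $u_h\in H^2\cap H_0^1(\Omega;\C^3)$, $h\to0$, which satisfy
\begin{equation}\label{quasi}
\|u_h\|=1,\qquad\|(P-1)u_h\|=O(h^2),\qquad\|h\dv u_h\|=O(h).
\end{equation}
Apply Theorem~\ref{measure} to the scalar functions $u_{h,j}+i^lu_{h,k}$, $0\le l\le3$. Along a subsequence we obtain a nonnegative Hermitian matrix of invariant measures $M_{jk}$, with
\[
\la\Op(a)u_{h,j},u_{h,k}\ra\to\int a\,dM_{jk}.
\]
Its trace $\m$ is a probability measure. The first lemma is the polarization argument of \cite{LZ,BL}.

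\begin{lemma}\label{planar}
For $\m$-almost every $\rho$, the ray through $\rho$ is planar.
\end{lemma}

\begin{proof}
Write $M=p(\rho)\,\m$, where $p$ is a matrix of trace one. Since $M$ and $\m$ are invariant, $p\circ\Phi_t=p$ almost everywhere for each $t$. Extension by zero commutes with the divergence on $H^1_0$, so \eqref{quasi} gives $\sum_j\xi_jp_{jk}=0$ almost everywhere. Hence for almost every $\rho$,
\[
\sum_j\xi_j(t)\,p_{jk}(\rho)=0\qquad\text{for all }t\in\mathbb Q\text{ and all }k.
\]
As $p(\rho)\neq0$ and $\xi(t)$ is piecewise continuous, all directions of the ray lie in a proper subspace of $\R^3$.
\end{proof}

By (A3) such a ray is periodic and transversal. Fix an interior point $\rho_0$ on it, and let $T$ be the period. Let $\I$ be the set of germs at $\rho_0$ of smooth functions $r$, with values in row vectors in $\C^3$, such that
\[
\|\Op(\chi r)u_h\|=O(h)
\]
for every $\chi\in C_c^\infty$ supported close enough to $\rho_0$. This set is closed under addition and under multiplication by smooth scalar germs.

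\begin{lemma}\label{rows}
If $t$ is regular, then $\xi(t)\in\I$.
\end{lemma}

\begin{proof}
Let $a=\chi\circ\Phi_t^{-1}$. By \eqref{quasi},
\[
\Op(a\xi)u_h=-i\Op(a)\,h\dv u_h+O(h)=O(h).
\]
Duhamel's formula and \eqref{quasi} give $U(t)u_h=e^{-it/2h}u_h+O(h)$. Therefore, by \eqref{egorov},
\[
\Op(\chi\,\xi(t))u_h=U(-t)\Op(a\xi)U(t)u_h+O(h)=O(h).\qedhere
\]
\end{proof}

Let $e_1,e_2,e_3$ be the coordinate row vectors. We say that a scalar germ $b$ \emph{annihilates} $u_h$ if $be_k\in\I$ for $k=1,2,3$. The next lemma is the heart of the proof.

\begin{lemma}\label{bracket}
There are real germs $b_1,b_2$ which annihilate $u_h$ and satisfy $\{b_1,b_2\}(\rho_0)\neq0$.
\end{lemma}

\begin{proof}
All times below are regular, and all differentials are taken at $\rho_0$. We are free to translate and rotate the coordinates.

\emph{Case 1: the ray is not contained in a line.} Let it lie in the plane $x_3=0$. Fix $t',t''$ such that $\xi(t')$ and $\xi(t'')$ are independent at $\rho_0$, and set
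\[
D_t=\det\big(\xi(t),\xi(t'),\xi(t'')\big).
\]
Multiplying the matrix with these three rows by its adjugate, we see from Lemma~\ref{rows} that $D_t$ annihilates $u_h$. At $\rho_0$ the third column of the matrix vanishes, so only the variation of that column contributes to $dD_t$. Moreover $\xi(t+T)=\xi(t)$ at $\rho_0$. Thus
\begin{equation}\label{dD}
d(D_{t+T}-D_t)=c_0\big(d\xi_3(t+T)-d\xi_3(t)\big)=c_0(\Phi_T^*-1)\,d\xi_3(t),
\end{equation}
where $c_0\neq0$ is the determinant of $\xi(t'),\xi(t'')$ in the plane.

Let $\mathcal M$ be the real span of the covectors $d\xi_3(t)$. It is invariant under $\Phi_T^*$. Its elements vanish on $V_0$, and so does $dx_3$, because changing the starting time or the speed keeps the ray in the plane. By (A3), $\Phi_T^*-1$ is injective on the covectors which vanish on $V_0$. Hence
\begin{equation}\label{onto}
(\Phi_T^*-1)\mathcal M=\mathcal M .
\end{equation}
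By \eqref{dD} and \eqref{onto}, every element of $\mathcal M$ is the differential of a real linear combination of the $D_t$.

Clearly $d\xi_3=d\xi_3(0)\in\mathcal M$. To see that $dx_3\in\mathcal M$, we write
\[
x_3(T)-x_3=\sum_k\ell_k\,\xi_3(t_k).
\]
Here the sum is over the straight segments traversed during $[0,T]$, the time $t_k$ belongs to the $k$th segment, and the smooth function $\ell_k(\rho)$ is the time spent on it. Since $\xi_3(t_k)=0$ at $\rho_0$, differentiation gives $(\Phi_T^*-1)dx_3\in\mathcal M$. By \eqref{onto} and injectivity, $dx_3\in\mathcal M$. We may therefore choose $b_1,b_2$ with $db_1=d\xi_3$ and $db_2=dx_3$. Their Poisson bracket at $\rho_0$ is $1$.

\emph{Case 2: the ray is a bouncing ball.} Let it lie on the $x_3$ axis, and put $z=(x_1,x_2,\xi_1,\xi_2)$. The row vector
\[
r_t=\xi(t)-\frac{\xi_3(t)}{\xi_3}\,\xi
\]
belongs to $\I$, and its third component is zero. It vanishes when $z=0$, since a ray which starts along the axis stays on it. Hence
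\begin{equation}\label{taylor}
r_t=\sum_{k\le2,\ a\le4}C^t_{ka}(\rho)\,z_ae_k
\end{equation}
with smooth $2\times4$ matrices $C^t$. Let $L_t$ be the derivative of $(\xi_1(t),\xi_2(t))$ with respect to $z$ at $\rho_0$. Then $C^t(\rho_0)=L_t\mp L_0$, with the same sign for $t$ and $t+T$. We claim that the complex span $\mathcal N$ of the matrices $C^t(\rho_0)$ contains all $2\times4$ matrices.

Since $L_{t+T}=L_t\PP$, the space $\mathcal N$ contains $L_t\PP^j(\PP-1)$ for all $j\geq0$. By (A4) the eigenvalues $\zeta$ of $\PP$ are simple. They differ from $\pm1$, because $\PP$ is symplectic. So $\mathcal N$ contains $L_t\Pi_\zeta$ for each of the rank one spectral projections $\Pi_\zeta$. It now suffices to show that, for each eigenvector $w$, the vectors $L_tw$ span $\C^2$.

Let $d$ be the length of the segment and let $\PP w=\zeta w$. The linearized ray with initial value $w$ hits the two ends alternately, at transverse positions $\zeta^nX$ and $\zeta^nY$, $n\in\mathbb Z$. Its transverse momenta on two consecutive legs are
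\begin{equation}\label{legs}
(Y-X)/d,\qquad(\zeta X-Y)/d,
\end{equation}
and both are among the $L_tw$. A reflection at the $i$th end changes the momentum by $-2K_i$ times the position. This gives
\begin{equation}\label{mirror}
(1+\zeta^{-1})Y=2(I-dK_1)X,\qquad(1+\zeta)X=2(I-dK_2)Y .
\end{equation}
If one of $X,Y$ vanished, then both would, and $w=0$. If they were parallel, then $K_1$ and $K_2$ would have a common eigenvector. Being real symmetric $2\times2$ matrices, they would then commute, contrary to (A4). So $X$ and $Y$ are independent, and since $\zeta\ne1$ so are the vectors \eqref{legs}. This proves the claim.

Choose eight times for which the $C^t(\rho_0)$ form a basis. Near $\rho_0$ we can then invert \eqref{taylor}, and we find that $z_ae_1,z_ae_2\in\I$ for all $a$. Since $\xi\in\I$ and $\xi_3\neq0$, also $z_ae_3\in\I$. We take $b_1=\xi_1$ and $b_2=x_1$.
\end{proof}

\begin{lemma}\label{nomass}
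The measure $\m$ vanishes in a neighborhood of $\rho_0$.
\end{lemma}

\begin{proof}
Let $\chi$ be real, with $\chi(\rho_0)=1$ and with small support on which $\{b_1,b_2\}\neq0$. The self-adjoint operators $B_i=\Op(\chi b_i)$ satisfy $\|B_iu_h\|=O(h)$. Hence
\[
h^{-1}|\la[B_1,B_2]u_h,u_h\ra|\le2h^{-1}\|B_1u_h\|\,\|B_2u_h\|=O(h),
\]
and in the limit $\int\{\chi b_1,\chi b_2\}\,d\m=0$. Since $b_1$ and $b_2$ annihilate $u_h$, they vanish $\m$-almost everywhere near $\rho_0$. We are left with $\int\chi^2\{b_1,b_2\}\,d\m=0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{res}]
If \eqref{resest} fails, there are $\tau_n\ge0$ and $u_n\neq0$ with
\begin{equation}\label{fail}
\|(\Delta+\tau_n^2)u_n\|_{H^{-1}}+\|\dv u_n\|=o\big(\la\tau_n\ra^{-2}\|\nabla u_n\|\big).
\end{equation}
Pairing with $u_n$ gives $\tau_n\|u_n\|=(1+o(1))\|\nabla u_n\|$. If a subsequence of $\tau_n$ is bounded, we normalize $\|\nabla u_n\|=1$. Rellich's theorem then produces a nonzero limit, which contradicts (A1).

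So $h=1/\tau_n\to0$. Normalize $\|u_n\|=1$, so that the left side of \eqref{fail} is $o(h)$. Let $\Pi$ be the spectral projection of $\sqrt{-\Delta}$ onto $[\tau_n-1,\tau_n+1]$. An eigenfunction expansion shows that
\[
\|\nabla(1-\Pi)u_n\|+\|(\Delta+\tau_n^2)\Pi u_n\|\lesssim\tau_n\|(\Delta+\tau_n^2)u_n\|_{H^{-1}}=o(1).
\]
Hence $u_h=\Pi u_n/\|\Pi u_n\|$ satisfies \eqref{quasi}.

By Lemma~\ref{planar}, (A3) and Theorem~\ref{measure}, the measure $\m$ is concentrated on interior points of planar rays. By Lemma~\ref{nomass} each such point has a neighborhood of measure zero, and countably many of these neighborhoods cover them all. Thus $\m=0$. This is impossible, since $\m$ has mass one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LE}]
Take the Fourier transform in time, with dual variable $\tau$. For $|\tau|\le\tau_0$, with $\tau_0$ small, we pair the first equation in \eqref{lin} with $\hat u$ and use Poincar\'e's inequality. This gives
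\[
\|\nabla\hat u\|+\la\tau\ra\|\hat u\|\lesssim\|\hat f\|+\|\hat\theta\|.
\]
For $|\tau|\ge\tau_0$ we use $\gamma\ne0$. The second and the first equation give, respectively,
\[
\|\dv\hat u\|\lesssim\|\hat g\|+|\tau|\|\hat\theta\|+\|\Delta\hat\theta\|,\qquad
\|(\mu\Delta+\tau^2)\hat u\|_{H^{-1}}\lesssim\|\hat f\|+\|\hat\theta\|+\|\dv\hat u\| .
\]
Pairing with $\hat u$ also shows that $|\tau|\|\hat u\|\lesssim\|\nabla\hat u\|+\|(\mu\Delta+\tau^2)\hat u\|_{H^{-1}}$. Proposition~\ref{res} now yields
\[
\|\nabla\hat u\|+\la\tau\ra\|\hat u\|\lesssim\la\tau\ra^2\big(\|\hat f\|+\|\hat g\|+\la\tau\ra\|\hat\theta\|+\|\Delta\hat\theta\|\big),
\]
and \eqref{LEest} follows from Plancherel's theorem.
\end{proof}

\section{Commuting with time derivatives}

Since \eqref{LEest} loses derivatives, we do not use it at the top order. We prove instead the following estimate, which holds in any smooth bounded domain.

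\begin{theorem}\label{higher}
There is $\delta>0$ such that every solution of \eqref{main} with $\Lambda\le\delta$ on $[0,t]$ satisfies
\begin{equation}\label{higherest}
E(t)\lesssim E(0)\exp\Big(C\int_0^t\Lambda(t')\,dt'\Big).
\end{equation}
\end{theorem}

Write $w=(\nabla u,\theta)$. All space-time derivatives of $w$ of order at most $s-1$ are $O(E^{1/2})$ in $L^2(\Omega)$. The same is true for $\nabla\theta$, with the single exception of $\partial_t^{s-1}\nabla\theta$. Each error term below is a smooth function of $w$ times a product of at least two derivatives of $w$, whose orders add up to at most $s$. All factors but one have order at most $s/2$, so they are bounded by $\Lambda$. The remaining factor is estimated in $L^2$.

We first show that time derivatives control all the others.

\begin{lemma}\label{elliptic}
If $\Lambda\le\delta$, then $E\approx\|\partial_t^su\|^2+\|\nabla\partial_t^{s-1}u\|^2+\|\partial_t^{s-1}\theta\|^2$.
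\end{lemma}

\begin{proof}
Write \eqref{main} in the form \eqref{lin}. The terms of $f$ and $g$ are smooth functions of $w$ times $w\,\partial_{t,x}w$, $w\,\nabla^2\theta$ or $\nabla w\,\nabla\theta$. Therefore
\[
\|\partial_t^j(f,g)\|_{H^{s-j-2}}\lesssim\Lambda E^{1/2},\qquad j\le s-2.
\]
Time derivatives preserve the boundary conditions. Elliptic regularity for the Laplace and Lam\'e operators thus gives, for $j\le s-2$,
\begin{align*}
\|\partial_t^j\theta\|_{H^{s-j}}&\lesssim\|\partial_t^{j+1}\theta\|_{H^{s-j-2}}+\|\partial_t^{j+1}u\|_{H^{s-j-1}}+\Lambda E^{1/2},\\
\|\partial_t^ju\|_{H^{s-j}}&\lesssim\|\partial_t^{j+2}u\|_{H^{s-j-2}}+\|\partial_t^j\theta\|_{H^{s-j-1}}+\Lambda E^{1/2}.
\end{align*}
We apply these successively with $j=s-2,\dots,0$ and absorb $\Lambda E^{1/2}$. The reverse inequality is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
Let $A=\psi_{FF}$, $B=\psi_{F\theta}$, $a=-\psi_{\theta\theta}$ and $K=k/(\theta_*+\theta)$, all evaluated at $w$. The second equation in \eqref{main} can be written as
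\[
\partial_tN=\dv(K\nabla\theta)+\frac{K\nabla\theta\cdot\nabla\theta}{\theta_*+\theta}.
\]
Set $v=\partial_t^{s-1}u$ and $\phi=\partial_t^{s-1}\theta$, and differentiate both equations $s-1$ times in $t$. We obtain
\begin{equation}\label{commuted}
\begin{split}
v_{tt}&=\dv(A\nabla v+B\phi)+G_1,\\
a\phi_t-B:\nabla v_t&=\dv(K\nabla\phi+G_2)+G_3+G_4,
\end{split}
\end{equation}
where
\begin{align*}
G_1&=\dv\big(\partial_t^{s-1}\psi_F-A\nabla v-B\phi\big),&
G_2&=[\partial_t^{s-1},K]\nabla\theta,\\
G_3&=a\phi_t-B:\nabla v_t-\partial_t^sN,&
G_4&=\partial_t^{s-1}\frac{K\nabla\theta\cdot\nabla\theta}{\theta_*+\theta}.
\end{align*}
Every term of $G_1$, $G_2$ and $G_3$ contains at least two differentiated factors of $w$, so none of the factors has order more than $s-1$. In $G_4$ the only factor of order $s$ is $\nabla\phi$. Hence
\begin{equation}\label{errors}
\|G_1\|+\|G_2\|+\|G_3\|\lesssim\Lambda E^{1/2},\qquad\|G_4\|\lesssim\Lambda\big(E^{1/2}+\|\nabla\phi\|\big).
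\end{equation}

We multiply the equations \eqref{commuted} by $v_t$ and $\phi$, respectively. This is legitimate at our level of regularity. Indeed, the first is a wave equation for $v$ with source $\dv(B\phi)+G_1\in L^2_tL^2$, and the second is a heat equation for $\phi$ with source in $L^2_tH^{-1}$. The standard energy identities \cite[Chapter 3]{LM} therefore apply. The two terms containing $B$ cancel, and
\[
\tilde E=\frac12\int_\Omega|v_t|^2+A\nabla v:\nabla v+a\phi^2\,dx
\]
satisfies
\[
\frac{d\tilde E}{dt}+\int_\Omega K\nabla\phi\cdot\nabla\phi\,dx\lesssim\Lambda E+\Lambda E^{1/2}\|\nabla\phi\| .
\]
Here we used \eqref{errors} and $|A_t|+|a_t|\lesssim\Lambda$. For small $\delta$ the matrix $K$ is positive definite, and $\tilde E\approx E$ by \eqref{psi} and Lemma~\ref{elliptic}. After absorbing $\|\nabla\phi\|$ we get $d\tilde E/dt\le C\Lambda\tilde E$. Gronwall's inequality gives \eqref{higherest}.
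\end{proof}

\section{Pointwise decay}

We now apply the local energy estimate at the lowest order. The derivatives it loses are recovered by interpolation with the top order bound.

\begin{theorem}\label{decay}
Let $\Omega$ be admissible and $\epsilon$ small. Suppose that a solution of \eqref{main} satisfies \eqref{boot} and $E\lesssim\epsilon^2$ on $[0,T_*]$. Then on this interval
\[
\E(t)\lesssim\epsilon^2\la t\ra^{-(s-5)/4},\qquad\Lambda(t)\lesssim\epsilon\la t\ra^{-3/2}.
\]
\end{theorem}

\begin{proof}
Let $2\le T\le T_*/2$ and $I=[T,2T]$. Put
\[
Q=\sup_J\|(u,\theta)\|_{H^4(J\times\Omega)},
\]
where $J$ runs over the subintervals of $I$ of length one. Let $\chi(t)$ be supported in $I$, equal to $1$ on $[T+1,2T-1]$, and with derivatives bounded uniformly in $T$. We apply Theorem~\ref{LE} to $(\chi u,\chi\theta)$.

The terms containing derivatives of $\chi$ are supported in two unit intervals, and they are $O(Q)$ in $H^2$. The nonlinear terms are smooth functions of derivatives of order at most two, and vanish quadratically. So by \eqref{boot}
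\[
\|(f,g)\|_{H^2(I\times\Omega)}\lesssim T^{1/2}Q\,\sup_I\Lambda\lesssim Q.
\]
Since $\E$ is nonincreasing, we obtain
\begin{equation}\label{dyadic}
T\,\E(2T)\le\int_I\E\,dt\lesssim\|\theta\|_{H^4(I\times\Omega)}^2+Q^2 .
\end{equation}

Let $\sigma=4/(s-1)$. On each $J\times\Omega$ the pair $(u,\theta)$ is $O(\epsilon)$ in $H^{s-1}$ and $O(\E(T)^{1/2})$ in $L^2$. By interpolation,
\[
Q^2\lesssim\E(T)^{1-\sigma}\epsilon^{2\sigma}.
\]
For the temperature, \eqref{energy} gives $\|\theta\|^2_{L^2(I\times\Omega)}\lesssim\E(T)$, with no factor of $T$. Interpolating on unit intervals and summing with H\"older's inequality, we get
\[
\|\theta\|_{H^4(I\times\Omega)}^2\lesssim\E(T)^{1-\sigma}(T\epsilon^2)^\sigma .
\]
Thus \eqref{dyadic} shows that $e=\E/\epsilon^2$ satisfies
\begin{equation}\label{recursion}
e(2T)\le C_1\big(e(T)/T\big)^{1-\sigma}.
\end{equation}

Let $\beta=(1-\sigma)/\sigma=(s-5)/4$, so that $(\beta+1)(1-\sigma)=\beta$. Choose $C_2$ so large that $e(T)\le C_2T^{-\beta}$ for $2\le T\le4$, and $C_2^\sigma\ge2^\beta C_1$. If $e(T)\le C_2T^{-\beta}$, then \eqref{recursion} gives
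\[
e(2T)\le C_1C_2^{1-\sigma}T^{-\beta}\le C_2(2T)^{-\beta}.
\]
The bound on $\E$ follows by induction.

For $t\le1$ we have $\Lambda\lesssim E^{1/2}\lesssim\epsilon$. For $t\ge1$ we use Sobolev embedding and interpolation on $[t-1,t]\times\Omega$:
\[
\Lambda(t)\lesssim\|(u,\theta)\|_{H^{m+3}([t-1,t]\times\Omega)}\lesssim\epsilon\la t\ra^{-\frac\beta2\left(1-\frac{m+3}{s-1}\right)}.
\]
For $s\ge40$,
\[
\frac\beta2\Big(1-\frac{m+3}{s-1}\Big)\ge\frac{(s-5)(s-12)}{16(s-1)}>\frac32,
\]
which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lincor}]
The operator $\mathcal A$ is invertible. For $V\in D(\mathcal A^{s-1})$, the elliptic estimates of Lemma~\ref{elliptic}, with $f=g=0$, show that the linear solution has $E(t)\lesssim\|\mathcal A^{s-1}V\|_{\mathcal H}^2$. The linear energy satisfies the analogue of \eqref{energy}, so the preceding proof applies without any smallness. It gives
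\[
\|e^{t\mathcal A}\mathcal A^{-(s-1)}\|^2_{\mathcal H\to\mathcal H}\lesssim\la t\ra^{-(s-5)/4}.
\]
By the moment inequality for the generator of a bounded semigroup,
\[
\|e^{t\mathcal A}\mathcal A^{-1}\|_{\mathcal H\to\mathcal H}^2\lesssim\|e^{t\mathcal A}\mathcal A^{-(s-1)}\|_{\mathcal H\to\mathcal H}^{2/(s-1)}\lesssim\la t\ra^{-\frac{s-5}{4(s-1)}}.
\]
It remains to take $s$ large.
\end{proof}

\section{Generic domains}

Fix a smooth bounded connected domain $\Omega_0$. Let $\mathcal X$ be the set of smooth embeddings $\partial\Omega_0\to\R^3$ which are isotopic to the inclusion, with the $C^\infty$ topology. It is a Baire space, and each of its elements bounds a domain diffeomorphic to $\Omega_0$. Theorem~\ref{vague} follows from Theorem~\ref{mainthm} and the next result. The use of jets to study periodic rays is due to Petkov and Stoyanov \cite{PS}.

\begin{proposition}\label{generic}
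The embeddings which bound an admissible domain form a residual subset of $\mathcal X$.
\end{proposition}

\begin{proof}
For a generic domain all eigenvalues of the scalar Dirichlet Laplacian are simple \cite{Mi,Uh}. As noted in \cite{LZ}, this implies (A1). Indeed, a vector eigenfunction is then $\varphi e$, with $\varphi$ real and $e\in\C^3$ constant. If $e\neq0$ and $e\cdot\nabla\varphi=0$, then $\varphi$ is constant along a family of parallel lines, so it vanishes.

For the other conditions we use the multijet transversality theorem \cite[Chapter II, Theorem 4.13]{GG}. To $n$ distinct points of $\Gamma$ we attach their positions $x_i$, inner normals $\nu_i$, second fundamental forms $K_i$ and, if needed, higher derivatives of $\Gamma$ written as a graph. The theorem implies that any semialgebraic set of such data of codimension greater than $2n$ is avoided by a residual set of embeddings. We will use this for countably many sets.

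\emph{Condition (A2).} The vanishing of the derivatives of orders $2,3,4,5$ of the graph function in a given tangent direction imposes four conditions. The direction depends on one parameter. So the codimension is at least $3>2$, and (A2) is generic.

\emph{Gliding arcs.} Suppose that a gliding arc lies in a plane with unit normal $e$. Its acceleration is a multiple of $\nu$, and by (A2) it is nonzero on a subarc. There $\nu\cdot e=0$, and the tangent is $\pm e\times\nu$. Differentiating along the subarc gives $K(e\times\nu,e)=0$. Each point of the subarc thus satisfies three conditions: it lies in the plane, $\nu\cdot e=0$, and $K(e\times\nu,e)=0$. Planes depend on three parameters, so four such points define a set of codimension at least $9>8$. Generically, then, every planar ray is a broken line. We call its points of transversal reflection vertices.

\emph{Periodicity.} Suppose that a planar ray has at least eight distinct vertices. Choose a finite string of consecutive vertices which contains exactly eight distinct points. At least six of them occur away from the two ends of the string. For these, the law of reflection determines $\nu_i$ from the eight positions, according to one of finitely many patterns. Since the positions are coplanar, the data $(x_i,\nu_i)_{i\le8}$ lie in a set of dimension at most $3+16+4=23$, in a space of dimension $40$. The codimension is at least $17>16$.

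So generically a planar ray has finitely many distinct vertices. Some ordered pair of consecutive vertices then occurs twice, and the ray is periodic.

\emph{Transversality.} Consider a periodic broken ray with $n$ distinct vertices, visited in a given cyclic pattern. There are countably many patterns. The positions determine all the normals, which already gives codimension at least $2n$. Suppose that a segment of the ray touches $\Gamma$ tangentially at a point $x'$. If $x'$ is one of the vertices, then three distinct vertices are collinear, and the codimension exceeds $2n$. Otherwise we add $x'$ to the list. It lies on the line through two vertices and its normal is orthogonal to that line, so the codimension is at least $2n+3>2(n+1)$. Both possibilities are generically excluded.

\emph{The Poincar\'e map.} For a fixed pattern and fixed positions, $\det(\PP-1)$ is a polynomial in $K_1,\dots,K_n$. It is not identically zero. To see this, take all $K_i$ negative definite, so that every mirror is dispersing. Along a transverse linearized ray $(\delta x,\delta\xi)$, the quantity $\delta x\cdot\delta\xi$ has derivative $|\delta\xi|^2$ on the segments. At each reflection it increases by a positive definite form in $\delta x$. Hence no nonzero linearized ray is periodic, and $\det(\PP-1)\ne0$. The equation $\det(\PP-1)=0$ therefore raises the codimension above $2n$, and (A3) is generic.

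\emph{Condition (A4).} For a bouncing ball, $K_1K_2-K_2K_1$ and the discriminant of the characteristic polynomial of $\PP$ are polynomials in $K_1,K_2$. The first is clearly nonzero. For the second, take $I-dK_1=\operatorname{diag}(2,3)$ and $K_2=0$. Then \eqref{mirror} gives $\zeta+\zeta^{-1}\in\{6,10\}$, so the four eigenvalues are distinct. The failure of (A4) thus has codimension greater than $4$, and the proof is complete.
\end{proof}

\end{document}
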